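\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pwp}{\mathbb{P}_g^{\mathrm{WP}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\hKS}{h_{\mathrm{KS}}}
\newcommand{\Op}{\operatorname{Op}_\hbar}
\newcommand{\dist}{\operatorname{dist}}
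\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Quantum limits of typical hyperbolic surfaces]{Typical hyperbolic surfaces have quantum limits of entropy greater than $1-\epsilon$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the eigenfunctions of a hyperbolic surface of large genus, chosen at random for the Weil--Petersson measure and then kept fixed while the eigenvalue goes to infinity. We show that, with probability close to one, every quantum limit has entropy at least $1-\epsilon$. The value $1$ would be quantum unique ergodicity, and the bound valid on all surfaces is $1/2$. Much of the work goes into an uncertainty principle for the first variation of lengths, which holds in the absence of tangles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Pwp$ be the Weil--Petersson probability on the moduli space of closed oriented hyperbolic surfaces of genus $g$. Anantharaman and Monk proved that $\lambda_1\geq 2/9-\epsilon$ \cite{AM}, and then that $\lambda_1\geq 1/4-\epsilon$ \cite{AM2}, with probability going to one; a polynomial rate was obtained in \cite{HMT}. These results rest on the fact that averaging over moduli space gives control on geodesics far longer than those one can handle on an individual surface. This article applies the same principle at the other end of the spectrum.

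A \emph{quantum limit} of a closed hyperbolic surface $X$ is a weak limit of the microlocal lifts of normalised Laplace eigenfunctions whose eigenvalues go to infinity. It is a probability measure $\nu$ on the unit tangent bundle $SX$, invariant under the geodesic flow. Its entropy $\hKS(\nu)$ lies in $[0,1]$, and equals $1$ only for the Liouville measure. The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} therefore says that $\hKS(\nu)=1$. We prove the following.

\begin{thm}\label{t:main}
There is a constant $C$ such that, for all $g\geq2$ and all genus $g$ surfaces $X$ outside a set of $\Pwp$-probability at most $C(\log g)^{-2}$, every quantum limit $\nu$ of $X$ satisfies
\[
\hKS(\nu)\geq 1-\frac{C}{(\log g)^{1/4}}.
\]
\end{thm}

In particular, the mass that $\nu$ gives to the union of all closed geodesics is at most $C(\log g)^{-1/4}$.

Anantharaman \cite{A} proved that $\hKS(\nu)>0$ on every surface, and Anantharaman--Nonnenmacher \cite{AN} that $\hKS(\nu)\geq1/2$. Dyatlov and Jin \cite{DJ} showed that $\nu$ has full support, and Lindenstrauss \cite{Lin} proved the conjecture for Hecke eigenfunctions on compact congruence surfaces. To our knowledge, no entropy bound beyond $1/2$ has been published for a non-arithmetic hyperbolic surface. The value $1/2$ is a real barrier, since it is attained by quantum cat maps \cite{FND}. Large genus quantum ergodicity theorems such as \cite{LMS} are of another nature: they concern most eigenfunctions in a bounded spectral window.

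Large genus is only used through a weak tangle-free hypothesis. We say that $X=\Gamma\backslash\Hy$ is \emph{$L$-sparse} if
\[
\#\{\gamma\in\Gamma: d(z,\gamma z)\leq L\}\leq L^2\qquad\text{for all }z\in\Hy .
\]
For example, any surface of systole greater than $L\geq1$ is $L$-sparse.

\begin{thm}\label{t:sparse}
There is a constant $C$ such that, for any $g\geq2$ and $L\geq1$, every quantum limit of almost every $L$-sparse surface of genus $g$ has entropy at least $1-CL^{-1/4}$.
\end{thm}

Combining this with the spectral gap of \cite{AM}, we obtain approximate equidistribution of \emph{all} high-frequency eigenfunctions.

\begin{thm}\label{t:equi}
Let $\epsilon>0$. With $\Pwp$-probability going to one as $g\to\infty$, for every orthonormal eigenbasis $(\psi_j)$ of $L^2(X)$ and every $1$-Lipschitz function $f:X\to[-1,1]$,
\[
\limsup_{j\to\infty}\Big|\int_X f|\psi_j|^2-\frac1{\operatorname{Area}(X)}\int_X f\Big|\leq\epsilon .
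\]
\end{thm}

The bound $1/2$ comes from the Ehrenfest time, which at frequency $r$ is of order $\log r$. We reach a large multiple of this time by varying the metric. How large a multiple depends on the surface, so we do not obtain quantum unique ergodicity itself.

As in \cite{AN}, the entropy bound follows by complex interpolation from an estimate on a non-unitary propagator. This propagator is a sum over long geodesics, in which we need square-root cancellation. When the metric moves by $r^{-3/4}$, the phase of each term moves at a speed given by the first variation of its length. Cancellation thus holds for most metrics if this first variation, a vector of $\R^{6g-6}$, nearly determines the geodesic. This is where tangles matter: the lengths of all geodesics in a pair of pants depend on three parameters only.

In Section~\ref{s:tf} we count linear relations between first variations on a sparse surface. In Section~\ref{s:fup} we deduce a fractal uncertainty principle, in the sense of \cite{BD}, with a random phase and a nearly optimal exponent. It gives the desired cancellation in Section~\ref{s:long}. We apply this to the propagator in Section~\ref{s:wkb} and conclude in Section~\ref{s:proof}.

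Several ideas are borrowed. Small perturbations of the Laplacian were used over logarithmic times in \cite{ER}, and cancellation in transfer operators with generic phases is the subject of \cite{Ts,FW}. Section~\ref{s:fup} combines the broad/narrow induction of \cite{BG} with a non-backtracking bound in the spirit of \cite{BBK,Pis}.

\section{The tangle-free hypothesis and its analytic implications}\label{s:tf}

We first check that typical surfaces are sparse.

\begin{lem}\label{l:prob}
For $L=\frac15\log g$, the probability that $X$ is not $L$-sparse is $\cO((\log g)^{-2})$.
\end{lem}

\begin{proof}
Monk and Thomas \cite{MT} prove that, outside a set of probability $\cO((\log g)^2g^{-1/2})$, the surface is $(\frac12\log g)$-tangle-free, and that then, for every $z$, the elements $\gamma$ with $d(z,\gamma z)<\frac14\log g$ lie in a cyclic group. By \cite[Theorem 4.2]{Mir}, the systole is at least $3/L$ outside a set of probability $\cO(L^{-2})$. When both hold, at most $2L^2/3+1$ elements move $z$ by at most $L$.
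\end{proof}

\begin{nota}
From now on, $L$ is larger than an absolute constant and $X=\Gamma\backslash\Hy$ is $L$-sparse. We set
\[
K=\lfloor L^{1/4}\rfloor,\qquad \eta=1/K,\qquad B=\lfloor e^{L/12}\rfloor,\qquad N=L^2 .
\]
The letters $C$ and $c$ denote positive \emph{absolute} constants. The symbols $\cO(\cdot)$ and $o(\cdot)$, and the words ``large enough'', may depend on $X$, $L$ and the other fixed data.
\end{nota}

The systole of $X$ is at least $1/N$. A ball of radius $\rho$ contains at most $CNe^{\rho}$ points of any orbit, so
\begin{equation}\label{e:tail}
\sum_{\gamma:\,d(z,\gamma z')\geq\rho}e^{-2d(z,\gamma z')}\leq CNe^{-\rho}\qquad(z,z'\in\Hy,\ \rho\geq0).
\end{equation}

\subsection{Boundary values of quadratic differentials}

Let $\Hy$ be the upper half-plane and $G=\mathrm{PSL}_2(\R)$. For $q$ holomorphic on $\Hy$ and $\alpha\in G$, we write $\alpha^*q=(q\circ\alpha)\alpha'^2$ and $\langle q\rangle(z)=(\Im z)^2|q(z)|$, so that $\langle\alpha^*q\rangle=\langle q\rangle\circ\alpha$. If $\|q\|:=\sup\langle q\rangle$ is finite, let
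\[
F_q(z)=\frac12\int_i^zq(\zeta)(z-\zeta)^2\,d\zeta .
\]
Then $F_q'''=q$, and $F_q$ vanishes at $i$ with its first two derivatives. For $|\Re z|\leq2$ and $\delta=\Im z\leq1/2$, integration gives
\begin{equation}\label{e:Fder}
|F_q''(z)|\leq C\|q\|/\delta,\qquad|F_q'(z)|\leq C\|q\|\log(1/\delta).
\end{equation}
So $F_q$ extends to $\R$, with modulus of continuity $C\|q\|\delta\log(1/\delta)$ in this region. Let $Z_q=\Re F_q$ on $\R$. For $|u|\leq2$ we have
\begin{equation}\label{e:Zint}
|Z_q(u)|\leq C\int\langle q\rangle(z)\,|dz|
\end{equation}
along the broken line from $i$ to $u+i$ to $u$. We also recall Bol's identity: $F_{\alpha^*q}-(F_q\circ\alpha)/\alpha'$ is a polynomial of degree at most $2$.

\begin{nota}
Let $\cQ$ be the real vector space of $\Gamma$-invariant $q$, with the norm $\|\cdot\|$, and $\cQ^*$ its dual. For $\alpha\in G$ and $u\in\R$, we define $Z^\alpha(u)\in\cQ^*$ by $q\mapsto Z_{\alpha^*q}(u)$. It depends on $\alpha$ only through $\Gamma\alpha$. A tilde on a function of $u$ means that we subtract the polynomial of degree at most $2$ which agrees with it at the \emph{nodes} $0,\frac12,1$. For an interval $I=[u_0,u_0+\rho)$, we put $\alpha_I(z)=u_0+\rho z$.
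\end{nota}

By Bol's identity,
\begin{equation}\label{e:scale}
Z^\alpha(u_0+\rho u)=\rho\,\widetilde Z^{\alpha\alpha_I}(u)+(\text{a $\cQ^*$-valued polynomial of degree $\leq2$ in }u).
\end{equation}

\subsection{Linear relations at one scale}

We cut $[0,1)$ into $B$ equal half-open intervals, called \emph{cells}. The next lemma says that an approximate linear relation between $n$ points leaves about $n/2$ of them free at most.

\begin{lem}\label{l:one}
Let $3\leq n\leq\exp(L^{2/3})$, let $\alpha_1,\dots,\alpha_n\in G$, and let $W\subset\cQ^*$ be a subspace of dimension less than $4n$. Let $\mathcal T$ be the set of tuples of cells $(J_1,\dots,J_n)$ for which there are $u_l\in J_l$ and real numbers $c_l$, $1\leq|c_l|\leq2$, with
\begin{equation}\label{e:rel}
\dist\Big(\sum_{l=1}^nc_l\widetilde Z^{\alpha_l}(u_l),W\Big)\leq B^{-2}.
\end{equation}
Then, for any non-negative functions $f_l$ on the set of cells,
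\[
\sum_{\mathcal T}\prod_{l=1}^nf_l(J_l)\leq B^{\eta n}\prod_{l=1}^n\|f_l\|_{\ell^2}.
\]
\end{lem}

\begin{proof}
\emph{Test differentials.} Fix a smooth function $\phi:\R\to[0,1]$, equal to $1$ on $[0,1]$ and supported in $[-1,2]$. The function $F_0(z)=\frac1{\pi i}\int\frac{\phi(u)\,du}{u-z}$ has real part $\phi$ on $\R$. Its third derivative $q_0$ is smooth up to $\R$ and is $\cO(|z|^{-4})$ at infinity, so $\langle q_0\rangle(z)\leq Ce^{-2d(z,i)}$. For an index $j$ and a cell $J$, let
\[
\Theta_{j,J}=\sum_{\gamma\in\Gamma}(\alpha_J^{-1}\alpha_j^{-1}\gamma)^*q_0\in\cQ .
\]
By \eqref{e:tail}, $\|\Theta_{j,J}\|\leq CN$. Let $\Omega_{j,l}$ be the set of $\kappa\in\alpha_j^{-1}\Gamma\alpha_l$ with $d(i,\kappa i)\leq6\log B$. It has at most $N$ elements, because $12\log B\leq L$. We claim that, for $u\in[0,1]$,
\begin{equation}\label{e:test}
\Big|\widetilde Z^{\alpha_l}(u)(\Theta_{j,J})-\sum_{\kappa\in\Omega_{j,l}}\widetilde\phi_{J,\kappa}(u)\Big|\leq\frac{CN}{B^{2}},
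\qquad\phi_{J,\kappa}(u):=\frac{\phi(\alpha_J^{-1}\kappa u)}{B\,\kappa'(u)} .
\end{equation}
Indeed, $\alpha_l^*\Theta_{j,J}$ is the sum of the $(\alpha_J^{-1}\kappa)^*q_0$ over $\kappa\in\alpha_j^{-1}\Gamma\alpha_l$. By Bol's identity, such a term contributes exactly $\widetilde\phi_{J,\kappa}(u)$. The terms with $\kappa\notin\Omega_{j,l}$ are centred at points $\kappa^{-1}\alpha_Ji$ at distance at least $5\log B-C$ from $i$. By \eqref{e:tail}, their sum $q$ satisfies $\langle q\rangle\leq CN$ everywhere, and $\langle q\rangle\leq CNB^{-2}$ on the part of the line in \eqref{e:Zint} where $\Im z\geq B^{-2}$. This proves the claim.

\emph{Exceptional cells and neighbours.} Let $3J$ be the closed interval with the same centre as $J$ and three times its length. We call $J$ \emph{exceptional for $j$} in either of two cases:
\begin{itemize}
\item $3J$ contains the image of a node by some $\kappa\in\bigcup_l\Omega_{j,l}$;
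\item $\kappa u\in3J$ for some $u\in J$ and some $\kappa\in\Omega_{j,j}\setminus\{1\}$.
\end{itemize}
In the second case $|\kappa u-u|\leq2/B$, and $\kappa$ multiplies $(u-u_+)/(u-u_-)$ by $e^{-\ell}$, where $u_\pm$ are its fixed points and $\ell\geq1/N$ is its translation length (omit a factor if a fixed point is infinite). So $u$ is within $CN/B$ of a fixed point. Hence at most $CnN^2$ cells are exceptional for $j$.

Put $\Lambda=16n^2N$. For a cell $J'$, let $\cN_{j,l}(J')$ be the set of cells $J$ such that $\kappa u\in3J$ and $\kappa'(u)\leq\Lambda$ for some $u\in J'$ and $\kappa\in\Omega_{j,l}$. The set $\{u\in J':\kappa'(u)\leq\Lambda\}$ consists of at most two intervals, whose images have length at most $\Lambda/B$. So $\#\cN_{j,l}(J')\leq Cn^2N^2$.

If $J$ is not exceptional for $j$, all the $\phi_{J,\kappa}$ in \eqref{e:test} vanish at the nodes. Therefore
\begin{align}
|\widetilde Z^{\alpha_j}(u)(\Theta_{j,J})-B^{-1}|&\leq CNB^{-2}&&\text{if }u\in J,\label{e:diag}\\
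|\widetilde Z^{\alpha_l}(u)(\Theta_{j,J})|&\leq N(\Lambda B)^{-1}+CNB^{-2}&&\text{if }u\in J'\text{ and }J\notin\cN_{j,l}(J').\label{e:off}
\end{align}

\emph{There are few isolated cells.} Fix $j$. Let $\mathcal J$ be the set of non-exceptional cells $J$ for which some tuple of $\mathcal T$ has $J_j=J$ and $J\notin\cN_{j,l}(J_l)$ for all $l\neq j$. For each $J\in\mathcal J$, choose such a tuple, and a vector $\mathbf z_J\in W$ within $B^{-2}$ of the corresponding sum in \eqref{e:rel}. Draw an arrow from $J$ to every cell of $\bigcup_{l=1}^n\cN_{j,l}(J_l)$. The out-degrees are at most $Cn^3N^2$. So, if $\#\mathcal J>Cn^4N^2$ with $C$ large, there are $4n$ cells of $\mathcal J$ with no arrow between two distinct ones.

On these cells, by \eqref{e:diag} and \eqref{e:off}, the matrix $(\mathbf z_J(\Theta_{j,J'}))$ has off-diagonal entries of modulus at most
\[
e:=\frac{2nN}{\Lambda B}+\frac{CnN}{B^2}<\frac1{4nB},
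\]
and diagonal entries of modulus at least $1/B-e$. It is diagonally dominant, hence invertible. This contradicts $\dim W<4n$, so $\#\mathcal J\leq Cn^4N^2$.

\emph{Conclusion.} For each $j$, every tuple of $\mathcal T$ now obeys one rule from a fixed list of at most $Cn^4N^2$ rules. A rule either fixes $J_j$, or has the form $J_j=\pi(J_l)$ for some $l\neq j$ and some function $\pi$. Choose one rule for each $j$, and draw an arrow $j\to l$ for each rule of the second kind. The cells indexed by the cycles of this graph determine all the others, for which we bound $f_j$ by $\|f_j\|_{\ell^2}$. A cycle has length at least $2$, and each of its cells determines the rest of the cycle. We apply the Cauchy--Schwarz inequality to two of its indices and the same crude bound to the others. Thus the tuples obeying the chosen rules contribute at most $\prod\|f_l\|_{\ell^2}$. Finally $Cn^4N^2\leq B^\eta$, since $\log n\leq L^{2/3}$ and $\eta\log B\geq L^{3/4}/13$.
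\end{proof}

\subsection{Linear relations at all scales}

Families of points may contain repetitions, and are counted with multiplicity.

\begin{lem}\label{l:all}
Let $n$ be as above, $\alpha\in G$, and $W_0\subset\cQ^*$ a subspace of dimension at most $2$. Let $\delta,\rho,\tau_1,\dots,\tau_n>0$. For each $l$, let $S_l$ be a finite family in a half-open interval $I_l$ of length $\rho/\tau_l$, with at most $m_l$ points in any interval of length $B^2\delta/\tau_l$. The number of $(y_l)\in\prod S_l$ such that
\[
\dist\Big(\sum_lc_lZ^\alpha(y_l),W_0\Big)\leq\delta\quad\text{for some real $c_l$ with }\tau_l\leq|c_l|\leq2\tau_l
\]
is at most $\max(1,\rho/\delta)^{\eta n}\prod_l(m_l\,\#S_l)^{1/2}$.
\end{lem}

\begin{proof}
If $\rho\leq B^2\delta$, then $\#S_l\leq m_l$ and the bound is trivial. Otherwise, write $y_l=\alpha_{I_l}(u_l)$. By \eqref{e:scale}, the sum $\sum(c_l/\tau_l)\widetilde Z^{\alpha\alpha_{I_l}}(u_l)$ is within $\delta/\rho<B^{-2}$ of a fixed subspace of dimension at most $3n+2<4n$. By induction, with $\rho/B$ in place of $\rho$, the number of solutions with $u_l$ in given cells $J_l$ is at most
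\[
\Big(\frac\rho{B\delta}\Big)^{\eta n}\prod_lf_l(J_l),\qquad f_l(J)=\big(m_l\,\#(S_l\cap\alpha_{I_l}J)\big)^{1/2}.
\]
We sum this using Lemma~\ref{l:one}.
\end{proof}

\section{An uncertainty principle for random phases}\label{s:fup}

\begin{nota}
Let $I_0=[-\frac32,-\frac12)$, $J_0=[\frac12,\frac32)$ and $s_0=K^{2K^2}$. For $x\in I_0$ and $y\in J_0$, we set
\[
D^\alpha(x,y)=\frac{Z^\alpha(y)-Z^\alpha(x)}{y-x}\in\cQ^* .
\]
We fix a Euclidean structure on $\cQ$, and let $\zeta$ be a standard Gaussian vector for it.
\end{nota}

\begin{prp}\label{p:fup}
Let $R$ be large enough and $\alpha\in G$. Let $S$ and $S'$ be non-empty families of at most $R^2$ points each, in $I_0$ and $J_0$ respectively. Put
\[
\sm=\max\big\{\#(S\cap I)\,\#(S'\cap J):\ I,J\text{ intervals},\ |I||J|\leq1/R\big\}.
\]
Outside an event of probability at most $R^{-4s_0}$, the matrix
$M=\big(e^{iRD^\alpha(x,y)(\zeta)}\big)_{x\in S,\,y\in S'}$
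satisfies $\|M\|^2\leq R^{9\eta}\,\sm$.
\end{prp}

\begin{proof}
Let $T=\lceil R^\eta\rceil$. We subdivide $I_0$ and $J_0$ repeatedly into $T$ equal parts. For intervals $I,J$ so obtained, let $M_{I,J}$ be the corresponding submatrix. If $|I||J|\leq1/R$, then $\|M_{I,J}\|^2\leq\sm$. There are $\cO(R)$ other pairs $(I,J)$. We show that each of them satisfies
\begin{equation}\label{e:step}
\|M_{I,J}\|\leq\cO(1)\max\Big(R^{4\eta}\sqrt\sm,\ \max_{I'}\|M_{I',J}\|,\ \max_{J'}\|M_{I,J'}\|\Big)
\end{equation}
outside an event of probability $8R^{-4s_0-3}$, where $I'$ and $J'$ run over the $T$ parts of $I$ and $J$. The proposition then follows by iterating \eqref{e:step} at most $K$ times.

Keep every other part of $I$ and every other part of $J$. This can be done in four ways, and it is enough to bound each resulting submatrix $M'$. Consider $H=\left(\begin{smallmatrix}0&M'\\M'^*&0\end{smallmatrix}\right)$ as a block matrix indexed by the parts. Let $\ell$ be the least odd integer with $\ell\geq K(4s_0+7)$, and $H^{[\ell]}$ the sum over non-backtracking walks defined in Lemma~\ref{l:nb}. By that lemma and Markov's inequality, \eqref{e:step} will follow from
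\begin{equation}\label{e:HS}
\E\|H^{[\ell]}\|^2\leq2R^4(R^{7\eta}\sm)^{\ell}.
\end{equation}

We bound the norm by the Hilbert--Schmidt norm of the block of $H^{[\ell]}$ going from $S$ to $S'$. Its square is a sum over pairs of walks of length $\ell$ with common endpoints $x_*\in S$ and $y_*\in S'$. Each walk alternates between the two families. A pair contributes $\E\,e^{iR\Phi(\zeta)}$, where $\Phi$ is the alternating sum of $D^\alpha$ along the closed walk they form. Pairs with $\|\Phi\|>\delta:=T/R$ contribute at most $1$ in total, so we only count the others.

Fix $x_*$ and $y_*$, in at most $R^4$ ways, and let $W_0$ be the span of $Z^\alpha(x_*)$ and $Z^\alpha(y_*)$. There remain $n=2(\ell-1)$ points, half of them in each family. Note that $n\leq\exp(L^{2/3})$. Modulo $W_0$, the vector $\Phi$ is a linear combination of the values of $Z^\alpha$ at these points. A point $x$ with neighbours $y,y'$ has coefficient
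\[
\pm\frac{y-y'}{(y-x)(y'-x)} .
\]
As the walk does not backtrack and we kept every other part, the modulus of this coefficient lies between $c|J|/T$ and $C|J|$. The same holds for a point $y$, with $|I|$ in place of $|J|$.

Fix the dyadic size $\tau_l$ of each coefficient, in $(C\log R)^n$ ways. Let $\rho$ be the least of the products of $\tau_l$ with the length, $|I|$ or $|J|$, of the interval containing the $l$-th point. Cover that interval by at most $CT$ intervals of length $\rho/\tau_l$. We have $\rho/\delta\leq R$, and we apply Lemma~\ref{l:all} to each choice of intervals.

For a point $x$, we take for $m_l$ the largest number $m$ of points of $S$ in an interval of length $CB^2T^2/(R|J|)$. For a point $y$, we take the analogous number $m'$, with $S'$ and $|I|$. By the definition of $\sm$,
\[
m\,\#(S'\cap J)\leq CB^2T^2\sm,\qquad m'\,\#(S\cap I)\leq CB^2T^2\sm .
\]
The number of choices for the $n$ points is therefore at most
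\[
(CTR^\eta\log R)^{n}\,(CB^2T^2\sm)^{n/2}\leq(R^{7\eta}\sm)^{\ell-1},
\]
which proves \eqref{e:HS}.
\end{proof}

\section{Cancellation in sums over long geodesics}\label{s:long}

We write $\cP(f)$ for the topological pressure of a continuous function $f$ on $SX$, so that $\cP(0)=1$. We use two standard facts, for which see \cite[Chapter 9]{Wal}. First, $\cP(f)$ is the maximal growth rate of $\sum_we^{\int_wf}$ over separated families of orbit segments $w$. Second, entropy being upper semicontinuous, every invariant probability measure satisfies
\begin{equation}\label{e:var}
\hKS(\nu)=\inf_f\big(\cP(f)-\nu(f)\big).
\end{equation}

Define $V:SX\to\cQ^*$ by $V(Y)(q)=\Re\,q(z)\,dz(Y)^2$ for a unit vector $Y$ based at $z$. Fix a smooth map $\omega:SX\to\cQ^*$. For a geodesic segment $w$ of length $t$, put
\begin{equation}\label{e:v}
v(w)=\int_wV+\omega(\dot w(t))-\omega(\dot w(0)).
\end{equation}

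\begin{prp}\label{p:long}
Fix a smooth real function $a$ on $SX$ with $\cP(2a)\leq1$, and a compact subset of $\Hy$. Let $t$ be large enough. Let $\cW$ be any family of geodesic segments of length $t$ in $\Hy$ which start in the compact set and end at distinct points of one $\Gamma$-orbit. Let $c_w$ be complex numbers with $|c_w|\leq\max(1,\exp\int_wa)$. If $\xi$ is uniform in a centred Euclidean ball of $\cQ$ of radius at least $e^{\eta t}$, then
\[
\E\Big|\sum_{w\in\cW}c_w\,e^{iv(w)(\xi)}\Big|^2\leq e^{(1+C\eta)t}.
\]
\end{prp}

\subsection{The first variation across a junction}

For $\alpha\in G$, let $v^\alpha(z,z')$ be the integral of $V$ on the segment from $\alpha z$ to $\alpha z'$. Define $U^\alpha(z)\in\cQ^*$ by $q\mapsto\Re\big(F'(z)-i\,\Im z\,F''(z)\big)$, where $F=F_{\alpha^*q}$.

\begin{lem}\label{l:junction}
Let $k$ be large, $x\in I_0$ and $y\in J_0$. If $z,z'\in\Hy$ satisfy $|z-x|+|z'-y|=\cO(e^{-k})$, then
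\[
v^\alpha(z,z')-v^\alpha(z,i)=\frac{2Z^\alpha(x)}{x+1/x}+U^\alpha(z')-2D^\alpha(x,y)+\cO(ke^{-k}).
\]
\end{lem}

\begin{proof}
On the geodesic from $x_*$ to $y_*$, the unit tangent vector at $z$ is $P(z)=(z-x_*)(y_*-z)/(y_*-x_*)$. The integral of $V$ evaluated at $q$ is $\Re\int F'''P\,dz$, which is the increment of
\[
\Psi=\Re(F''P-F'P'+FP''),\qquad P''=-2/(y_*-x_*).
\]
At a point of height $\delta$ near $y_*$, we have $P=-i\delta+\cO(\delta^2)$ and $P'=-1+\cO(\delta)$. Near $x_*$ both signs are reversed. For the geodesic through $z$ and $z'$, the endpoints are within $\cO(e^{-k})$ of $x$ and $y$. So \eqref{e:Fder} gives
\[
v^\alpha(z,z')=U^\alpha(z)+U^\alpha(z')-2D^\alpha(x,y)+\cO(ke^{-k}).
\]
For the geodesic through $z$ and $i$, the endpoints are within $\cO(e^{-k})$ of $x$ and $-1/x$, and $\Psi(i)=0$. Hence $v^\alpha(z,i)=U^\alpha(z)-2Z^\alpha(x)/(x+1/x)+\cO(ke^{-k})$. We subtract the two formulas.
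\end{proof}

\subsection{Proof of Proposition \ref{p:long}}

\emph{Step 1: reduction to one type.} Identify $G$ with $S\Hy$, the identity being the unit vector at $i$ which points towards $1$. Fix a $\Gamma$-invariant subset of $G$ which is finite modulo $\Gamma$ and $\epsilon_0$-dense, for a small $\epsilon_0$. Let $k_0=t/s_0$. For $w\in\cW$ and $0\leq m\leq s_0$, choose $\alpha_m$ in this subset within $\epsilon_0$ of $\dot w(mk_0)$. The \emph{type} of $w$ consists of:
\begin{itemize}
\item the classes $\Gamma\alpha_m$;
\item the integer parts $a_m$ of the integrals of $a$ on $w([(m-1)k_0,mk_0])$;
\item the vectors $\alpha_0^{-1}\dot w(0)$ and $\alpha_{s_0}^{-1}\dot w(t)$, rounded to precision $e^{-\eta t}$.
\end{itemize}
There are at most $e^{7\eta t}$ types. By the triangle inequality, we may assume that all of $\cW$ has the same type.

Call $\alpha_{m-1}^{-1}\alpha_m$ the $m$-th \emph{step} of $w$. The steps determine $w$ up to $\cO(1)$ choices. Distinct $m$-th steps give separated orbit segments, up to bounded multiplicity. Since $\cP(0)=1$ and $\cP(2a)\leq1$, the number of $m$-th steps which occur is at most $e^{\min(k_0,\,k_0-2a_m)+o(t)}$. Let $\sh_m$ be the point of $[0,1]$ closest to $1-2a_m/k_0$. Let $\sh$ be the function on $[0,t]$ equal to $\sh_m$ on $[(m-1)k_0,mk_0)$, and $\mathsf H=\int_0^t\sh$. There are then at most $e^{\sh_mk_0+o(t)}$ possible $m$-th steps, and
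\[
|c_w|^2\leq e^{t-\mathsf H+o(t)} .
\]
We majorise the indicator function of the ball by a non-negative function with compactly supported Fourier transform. It then suffices to prove that
\begin{equation}\label{e:pairs}
\#\{(w,w')\in\cW^2:\ v(w)-v(w')=\cO(e^{-\eta t})\}\leq e^{\mathsf H+C\eta t}.
\end{equation}

\emph{Step 2: choice of a scale.} Let $\sh^{(l)}$ be obtained by averaging $\sh$ on consecutive intervals of length $t/K^l$. The $K^2$ functions $\sh^{(l+2)}-\sh^{(l)}$, for $l=0,2,\dots,2K^2-2$, are orthogonal for the uniform probability on $[0,t]$, and their sum has norm at most $1$. We fix $l$ for which this difference has norm at most $\eta$, and set
\[
s=K^{l+1},\qquad k=t/s,\qquad R=e^{(1-\eta)k}.
\]
Thus $k_0\leq\eta k$ and $k\leq\eta t$. For $1\leq j<s$, let $e_j$ be the integral of $|\sh^{(l+2)}-\sh^{(l)}|$ on $[(j-1)k,(j+1)k]$, so that $\sum e_j\leq2\eta t$. If $K\nmid j$, then $\sh^{(l)}$ has a constant value $\bar\sh_j$ on this interval, and every subinterval $\mathcal I$ satisfies
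\begin{equation}\label{e:flat}
\int_{\mathcal I}\sh\leq\bar\sh_j|\mathcal I|+e_j+2\eta k .
\end{equation}

\emph{Step 3: factorisation.} The $j$-th \emph{block} $\bb_j$ of $w$ is its sequence of steps between the times $(j-1)k$ and $jk$. Let $\cB_j$ be the set of $j$-th blocks which occur; it has at most $e^{k+o(t)}\leq R^2$ elements. For a block $\bb$ whose steps have product $\pi\in G$, put
\[
x(\bb)=\Re(\pi^{-1}i)\in I_0,\qquad y(\bb)=\Re(\pi i)\in J_0 .
\]
Write $\alpha_{(j)}$ for the element $\alpha_m$ with $mk_0=jk$. Let $o_j=\alpha_{(j)}i$ for $0<j<s$. Let $o_0$ and $o_s$ be the approximations of $w(0)$ and $w(t)$ given by the rounded vectors.

Geodesics with close endpoints converge exponentially. So $v(w)$ equals the integral of $V$ on $[o_0,o_s]$, up to a constant depending on the type and an error $\cO(e^{-\eta t})$. We write this integral as a telescopic sum, whose terms are the differences between the integrals on $[o_0,o_{j+1}]$ and $[o_0,o_j]$. In the chart $\alpha_{(j)}$, the points $o_0$ and $o_{j+1}$ are within $\cO(e^{-k})$ of $x(\bb_j)$ and $y(\bb_{j+1})$. The position of $o_{j+1}$ in this chart depends only on $\bb_{j+1}$, and the integral on $[o_0,o_1]$ only on $\bb_1$. By Lemma~\ref{l:junction}, there are functions $v_j:\cB_j\to\cQ^*$ such that $v(w)=v_*(\bb_1,\dots,\bb_s)+\cO(ke^{-k})$, where
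\[
v_*(\bb_1,\dots,\bb_s)=\sum_{j=1}^sv_j(\bb_j)-2\sum_{j=1}^{s-1}D^{\alpha_{(j)}}\big(x(\bb_j),y(\bb_{j+1})\big).
\]
The functions $D^{\alpha_{(j)}}$ are fixed by the type, so $v_*$ is defined on all of $\prod\cB_j$.

For the pairs in \eqref{e:pairs}, the two values of $v_*$ differ by $o(1/R)$. As the Fourier transform of a Gaussian is positive, the number of these pairs is at most
\begin{equation}\label{e:prod}
\cO(1)\,\E\Big|\sum_{\prod\cB_j}e^{-\frac i2Rv_*(\zeta)}\Big|^2\leq\cO(1)\,\#\cB_1\,\#\cB_s\ \E\prod_{j=1}^{s-1}\|M_j\|^2 .
\end{equation}
Here $M_j$ is the matrix of Proposition~\ref{p:fup} for $\alpha_{(j)}$ and the families $x(\cB_j)$, $y(\cB_{j+1})$. The terms $v_j$ have disappeared because they only insert diagonal unitary matrices in the product of the $M_j$.

\emph{Step 4: the norms.} Let $\sm_j$ be the number $\sm$ attached to $M_j$. Suppose that $y(\bb_{j+1})$ lies in a given interval of length $e^{-\tau'}$, with $0\leq\tau'\leq k$. For $0\leq mk_0-jk\leq\tau'$, the point $\alpha_{(j)}^{-1}\alpha_mi$ is then confined to a ball of bounded radius. So the steps before time $jk+\tau'$ have $\cO(1)$ possibilities, and the number of such blocks is at most
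\[
\exp\Big(\int_{jk+\tau'}^{(j+1)k}\sh+k_0+o(t)\Big).
\]
The symmetric bound holds for the blocks $\bb_j$ with $x(\bb_j)$ in an interval of length $e^{-\tau}$. In the definition of $\sm_j$ we may take $\tau+\tau'\geq(1-\eta)k$. By \eqref{e:flat},
\[
\log\sm_j\leq\bar\sh_jk+2e_j+C\eta k\qquad\text{if }K\nmid j .
\]
For the remaining $j$, at most $\eta s$ in number, $\log\sm_j\leq3k$. Hence $\sum_j\log\sm_j\leq\mathsf H+C\eta t$.

By Proposition~\ref{p:fup}, we have $\prod\|M_j\|^2\leq e^{\mathsf H+C\eta t}$ outside an event of probability $sR^{-4s_0}\leq e^{-3t}$. On that event, the product is at most $e^{2t+o(t)}$. Inserting this in \eqref{e:prod} proves \eqref{e:pairs}. \qed

\section{Expression of the propagator as a sum over geodesics}\label{s:wkb}

Let $(\mathbf g_\theta)$ be a smooth family of hyperbolic metrics on a fixed surface, where $\theta$ runs over a ball of $\R^{6g-6}$ forming a relatively compact chart of Teichm\"uller space. By Moser's theorem, we may assume that all these metrics have the same area form. Their non-negative Laplacians $\Delta_\theta$ are then self-adjoint on the same space $L^2$. We identify all their unit tangent bundles with the bundle of rays of the cotangent bundle.

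\begin{nota}\label{n:op}
Let $f$ be a smooth real function on this bundle. We extend it to a compactly supported symbol, homogeneous of degree $0$ near all the unit cospheres. We let $\Op(f)$ be a self-adjoint quantisation of it, with kernel supported in a small neighbourhood of the diagonal.

Let $\theta_0$ be such that $X=(\Gamma\backslash\Hy,\mathbf g_{\theta_0})$ is $L$-sparse, and let $P_0\geq\cP(f)$, the pressure being computed on $X$. We put
\[
a=\tfrac12(f-P_0+1),\qquad A=\tfrac12(\Op(f)-P_0+1),
\]
so that $\cP(2a)\leq1$. For a large integer $r$, we set
\[
\hbar=1/r,\qquad t=\tfrac K5\log r,\qquad\theta=\theta_0+\hbar\xi,
\]
where $\xi$ is uniform in the ball $|\xi|\leq r^{1/4}$. Note that $r=e^{5\eta t}$. For $\beta$ in the half-disc $\mathbb D_+=\{|\beta|\leq1,\ \Re\beta\geq0\}$, we define
\[
\cU_\xi(\beta)=\exp\big(t(\beta A-\tfrac{i\hbar}2\Delta_\theta)\big).
\]
\end{nota}

The derivative of $\mathbf g_\theta$ at $\theta_0$ in a direction $\xi$ is the sum of a tensor $2\Re(q_\xi\,dz^2)$ and a Lie derivative of the metric, and $\xi\mapsto q_\xi$ is an isomorphism onto $\cQ$ \cite[Chapters 1--2]{Tro}. We use it to identify $\R^{6g-6}$ with $\cQ$. Along a geodesic, the Lie derivative integrates to boundary terms. So, for a suitable $\omega$ in \eqref{e:v},
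\begin{equation}\label{e:firstvar}
\int_w\tfrac12\,\partial_\xi\mathbf g(\dot w,\dot w)=v(w)(\xi).
\end{equation}

For $\mu\in\R$ and $b\in\partial\Hy$, let $e_{\mu,b}$ be the Poisson kernel at $b$, normalised at $i$, raised to the power $\frac12-i\mu$. Fix $\chi\in C_c^\infty(\Hy)$ equal to $1$ on the $1$-neighbourhood of a compact fundamental domain $\mathcal F$. Put
\[
E_{\mu,b}=\sum_{\gamma\in\Gamma}(\chi e_{\mu,b})\circ\gamma .
\]

\begin{prp}\label{p:wkb}
For $r$ large enough, all $|\mu-r|\leq r^{2/3}$, all $b$ and all $\beta\in\mathbb D_+$,
\[
\E\|\cU_\xi(\beta)E_{\mu,b}\|_{L^2}^2\leq e^{C\eta t}.
\]
\end{prp}

\begin{proof}
We use the WKB method on $\Hy$. After a rotation about $i$, the plane wave is $e_\mu=y^{1/2-i\mu}$. Let $Y=-y\partial_y$, with flow $\Phi_s(x+iy)=x+ie^{-s}y$, and let $\sigma=\hbar\mu=1+\cO(r^{-1/3})$. We view $a$ and $\widehat V(\xi):=\frac12\partial_\xi\mathbf g(Y,Y)$ as functions on $\Hy$, the first by evaluating it on $Y$. Derivatives are measured in the hyperbolic metric. The operators are $\Gamma$-invariant, so all bounds are uniform in the base point and in $b$.

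\emph{The conjugated operator.} By stationary phase \cite[Chapters 3--4]{Zw}, for any $J$,
\[
e_\mu^{-1}A(e_\mu u)=au+\sum_{1\leq j<J}\hbar^jL_ju+\cO\big(\hbar^J\|u\|_{C^{2J+3}}\big).
\]
Here $L_j$ is a differential operator of order at most $2j$, and the norm is taken on a unit ball about the point considered. Next,
\[
e_\mu^{-1}\Delta_{\theta_0}e_\mu=\mu^2+\tfrac14+(1-2i\mu)Y+\Delta_{\theta_0}.
\]
We expand $\Delta_\theta$ in powers of $\hbar\xi$. In $\hbar\,e_\mu^{-1}\Delta_\theta e_\mu$, a term of degree $p$ in $\xi$ which contains $\mu^{2-p'}$ has size $\hbar^{p+p'-1}$ and involves at most $p'$ derivatives. Therefore
\[
e_\mu^{-1}\Big(\beta A-\tfrac{i\hbar}2\big(\Delta_\theta-\mu^2-\tfrac14\big)\Big)e_\mu\sim-\sigma Y+i\sigma^2\widehat V(\xi)+\beta a+\sum_{j\geq1}\hbar^jQ_j .
\]
Each $Q_j$ is a polynomial of total degree at most $2j$ in $\xi$ and the derivatives, whose coefficients are bounded with all their derivatives.

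\emph{The transport equations.} For $0\leq s\leq t$, let
\[
\mathcal E_s(z)=\exp\int_0^s\big(i\sigma^2\widehat V(\xi)+\beta a\big)(\Phi_{-\sigma s'}z)\,ds' .
\]
Composition with $\Phi_{-s'}$, for $s'\geq0$, does not increase derivatives along $y\partial_x$ and $y\partial_y$. So $Q_j'=\mathcal E_s^{-1}Q_j\mathcal E_s$ has the same form as $Q_j$, with bounds $t^{\cO(1)}$ on the coefficients. Put $u_0=\chi\circ\Phi_{-\sigma s}$, and for $j\geq1$ solve
\[
(\partial_s+\sigma Y)u_j=\sum_{m=1}^jQ_m'u_{j-m},\qquad u_j|_{s=0}=0 .
\]
By induction, $u_j$ is supported in $\Phi_{\sigma s}(\operatorname{supp}\chi)$. It is a polynomial in $\xi$ of degree at most $2j$, whose coefficients are $t^{\cO(1)}$ with all their derivatives.

Since $|\xi|\leq\hbar^{-1/4}$, the function $e_\mu\mathcal E_s\sum_{j<J}\hbar^ju_j$, multiplied by $e^{-is\hbar(\mu^2+1/4)/2}$, solves the evolution equation up to an error $\cO(\hbar^{J/2-1}e^{C_1t})$. The constant $C_1$ does not depend on $J$. The $1$-neighbourhood of the support of this function contains $\cO(e^{t})$ points of each orbit. We sum over $\Gamma$ and use Duhamel's formula, the propagator at time $s$ having norm at most $e^{s\|A\|}$. As $t=\cO(\log r)$, we can fix $J$ so that the total error in $L^2$ is at most $1$.

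\emph{The sum over geodesics.} For $z\in X$, let $\cW$ be the family of flow lines of $Y$, of length $\sigma t$, going from $\operatorname{supp}\chi$ to a lift of $z$. At their endpoints $|e_\mu|=\cO(e^{-\sigma t/2})$. By \eqref{e:firstvar}, the approximate value of $\cU_\xi(\beta)E_{\mu,b}$ at $z$ is
\[
t^{\cO(1)}e^{-\sigma t/2}\sum_{|p|\leq2J}(\hbar^{1/4}\xi)^p\sum_{w\in\cW}c_{p,w}\,e^{iv(w)(\sigma\xi)} ,
\]
where $p$ is a multi-index and the $c_{p,w}$ do not depend on $\xi$. Since $0\leq\Re\beta\leq1$ and $(\sigma-1)t\to0$, we have $|c_{p,w}|\leq\max(1,\exp\int_wa)$. The vector $\sigma\xi$ is uniform in a ball of radius $\sigma r^{1/4}\geq e^{\eta\sigma t}$. We apply Proposition~\ref{p:long}, with length $\sigma t$, and integrate over $z$.
\end{proof}

\section{Proof of the main result}\label{s:proof}

We first turn the bound on the propagator into a bound on all eigenfunctions of frequency close to $r$. We keep Notation~\ref{n:op}.

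\begin{prp}\label{p:local}
There is an absolute constant $C_0$ with the following property. For $r$ large enough and $\xi$ outside an event of probability $r^{-2}$, every normalised eigenfunction $\psi$ of $\Delta_\theta$ with eigenvalue in $[r^2,(r+1)^2]$ satisfies
\begin{equation}\label{e:good}
\langle\Op(f)\psi,\psi\rangle\leq P_0-1+C_0\eta .
\end{equation}
\end{prp}

\begin{proof}
Let $\mathcal C$ be the semicircle in the boundary of $\mathbb D_+$. By Proposition~\ref{p:wkb}, Markov's inequality and the relation $r=e^{5\eta t}$,
\begin{equation}\label{e:event}
\int_{\mathcal C}\int_{|\mu-r|\leq r^{2/3}}\int_{\partial\Hy}\|\cU_\xi(\beta)E_{\mu,b}\|\,db\,d\mu\,|d\beta|\leq e^{C\eta t}
\end{equation}
outside an event of probability $r^{-2}$. Here $db$ is the visual measure from $i$. We assume that \eqref{e:event} holds.

\emph{Decomposition into plane waves.} Fix $\varrho$ with $\varrho(0)=1$ and $\widehat\varrho\in C_c^\infty(-1,1)$. Let
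\[
m(\mu)=\varrho\Big(\frac{\mu-r}{\sqrt r}\Big)+\varrho\Big(\frac{-\mu-r}{\sqrt r}\Big),\qquad\Pi=m\Big(\sqrt{\Delta_{\theta_0}-\tfrac14}\Big).
\]
As $|\theta-\theta_0|\leq r^{-3/4}$, elliptic regularity gives $\|(\Delta_{\theta_0}-r^2)\psi\|=\cO(r^{5/4})$. So all but $o(1)$ of the mass of $\psi$ lies at frequencies $|\mu-r|\leq r^{1/3}$, and $\|\Pi\psi-\psi\|=o(1)$.

On $\Hy$, the kernel of $\Pi$ is supported in $d(z,z')\leq1$. By spherical inversion \cite[Introduction, \S4]{Hel}, it equals
\[
\mathsf k(z,z')=\frac1{2\pi}\int_0^\infty\int_{\partial\Hy}m(\mu)\,e_{\mu,b}(z)\overline{e_{\mu,b}(z')}\,\mu\tanh(\pi\mu)\,db\,d\mu .
\]
We insert this in $\Pi\psi(z)=\sum_\gamma\chi(\gamma z)\int_{\mathcal F}\mathsf k(\gamma z,z')\psi(z')\,dz'$. Up to $\cO(r^{-\infty})$, this writes $\Pi\psi$ as an integral of the $E_{\mu,b}$ over $|\mu-r|\leq r^{2/3}$, with density $\cO(r)$.

\emph{Interpolation.} Consider the entire function
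\[
\Xi(\beta)=\langle\cU_\xi(\beta)\Pi\psi,\ \cU_\xi(0)\psi\rangle .
\]
For imaginary $\beta$, the operator $\cU_\xi(\beta)$ is unitary, so $|\Xi(\beta)|\leq1+o(1)$. By \eqref{e:event}, we have $\int_{\mathcal C}|\Xi|\leq e^{C\eta t}$. The harmonic measure of $\mathbb D_+$ seen from $x\in(0,\frac12)$ has density at most $Cx$ on $\mathcal C$. Subharmonicity of $\log|\Xi|$ and Jensen's inequality therefore give
\[
\log|\Xi(x)|\leq C\eta tx+o(1).
\]
Take $x=\tau/t$ for a small fixed $\tau>0$. Since $\psi$ is an eigenfunction of $\Delta_\theta$, Duhamel's formula gives
\[
\Xi(\tau/t)=1+\tau\langle A\psi,\psi\rangle+\cO(\tau^2)+o(1).
\]
Thus $\langle A\psi,\psi\rangle\leq C\eta+\cO(\tau)+o(1)$. We choose $\tau$ small, then $r$ large, and obtain \eqref{e:good}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sparse}]
By enlarging $C$, we may assume that $L$ is large. Fix a chart, a function $f$ and a number $P_0$. Let $\mathrm{Bad}_r$ be the set of parameters $\theta$ for which \eqref{e:good} fails for some normalised eigenfunction with eigenvalue in $[r^2,(r+1)^2]$. This set does not depend on $\theta_0$.

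Let $\Sigma$ be the set of $\theta_0$ such that the surface is $L$-sparse and $\cP(f)\leq P_0$. Let $\Sigma_n$ be the set of $\theta_0\in\Sigma$ for which Proposition~\ref{p:local} holds for all $r\geq n$. Then $\Sigma=\bigcup_n\Sigma_n$.

For $r\geq n$, choose a maximal $r^{-3/4}$-separated subset of $\Sigma_n$. The balls of radius $r^{-3/4}$ about its points cover $\Sigma_n$ and have total volume $\cO(1)$. In each of them, $\mathrm{Bad}_r$ occupies a proportion at most $r^{-2}$. So $\Sigma_n\cap\mathrm{Bad}_r$ has outer Lebesgue measure $\cO(r^{-2})$. By the Borel--Cantelli lemma, almost every point of $\Sigma$ lies in only finitely many sets $\mathrm{Bad}_r$. At such a point, every quantum limit satisfies $\nu(f)\leq P_0-1+C_0\eta$.

We apply this to countably many charts, a countable dense set of functions $f$, and all rational $P_0$. The Weil--Petersson measure is smooth. So, for almost every $L$-sparse surface, every quantum limit $\nu$ and every continuous $f$,
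\[
\cP(f)-\nu(f)\geq1-C_0\eta .
\]
By \eqref{e:var}, $\hKS(\nu)\geq1-C_0\eta\geq1-2C_0L^{-1/4}$.
\end{proof}

Theorem~\ref{t:main} follows from Theorem~\ref{t:sparse} and Lemma~\ref{l:prob}.

\begin{proof}[Proof of Theorem~\ref{t:equi}]
By \cite[Theorem 1.1]{AM}, we have $\lambda_1\geq1/5$ with probability going to one. Subtract its mean from $f$. Every limit point of $\int f|\psi_j|^2$ equals $\nu(f)$ for some quantum limit $\nu$. We apply Lemma~\ref{l:gap} to $\pm f$, with $\delta$ small in terms of $\epsilon$, and conclude by Theorem~\ref{t:main}.
\end{proof}

\appendix

\section{Discarding walks that backtrack}

\begin{lem}\label{l:nb}
Let $H=(H_{uv})$ be a Hermitian block matrix with $H_{uu}=0$, and let $\sigma$ be the largest norm of a block row. Let $H^{[\ell]}$ be the block matrix whose entry $(u_0,u_\ell)$ is the sum of $H_{u_0u_1}\cdots H_{u_{\ell-1}u_\ell}$ over the walks with $u_{j-1}\neq u_{j+1}$ for all $0<j<\ell$. Then
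\[
\|H\|\leq\max\big(2^\ell\sigma,\ (2\|H^{[\ell]}\|)^{1/\ell}\big).
\]
\end{lem}

\begin{proof}
For $p\geq1$, let $H^{(p)}$ be the sum over the walks of length $p$ which go back and forth along a single edge. Thus $H^{(1)}=H$. We claim that $\|H^{(p)}\|\leq\sigma^p$ for $p\geq2$.

If $p$ is even, $H^{(p)}$ is block diagonal, with blocks
\[
\sum_v(H_{uv}H_{vu})^{p/2}\leq\sigma^{p-2}\sum_vH_{uv}H_{vu}\leq\sigma^p .
\]
If $p$ is odd, its entries are $H_{uv}C_{uv}H_{uv}$ with $\|C_{uv}\|\leq\sigma^{p-2}$. By the Cauchy--Schwarz inequality,
\[
|\langle H^{(p)}f',f\rangle|\leq\sigma^{p-2}\sum_{u,v}\|H_{uv}f_v'\|\,\|H_{vu}f_u\|\leq\sigma^p\|f\|\|f'\| .
\]

Inclusion-exclusion on the conditions $u_{j-1}=u_{j+1}$ gives
\[
H^{[\ell]}=\sum_{n}\ \sum_{p_1+\dots+p_n=\ell}(-1)^{\ell-n}H^{(p_1)}\cdots H^{(p_n)} .
\]
As $\sigma\leq\|H\|$, it follows that $\|H^\ell-H^{[\ell]}\|\leq2^{\ell}\sigma^2\|H\|^{\ell-2}$. If $\|H\|\geq2^\ell\sigma$, this is at most $\frac12\|H\|^\ell$, and then $\|H^{[\ell]}\|\geq\frac12\|H\|^\ell$.
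\end{proof}

\section{Uniformity of the passage from entropy to equidistribution}

The point of the following lemma is that $T$ does not depend on the surface.

\begin{lem}\label{l:gap}
For each $\delta\in(0,1)$, there is $T$ with the following property. Let $X$ be any closed hyperbolic surface with $\lambda_1\geq1/5$, and $f:X\to[-2,2]$ a $1$-Lipschitz function of mean zero. Then every invariant probability measure $\nu$ on $SX$ satisfies
\[
\nu(f)\leq C\delta+T(1-\hKS(\nu)).
\]
\end{lem}

\begin{proof}
Normalise the area of $X$ to $1$. For $T\geq2/\delta$ and $0\leq\beta\leq1$, let $\cA_\beta u(z)$ be the average of $u(z')\exp(\beta\int_{[z,z']}f)$ over the annulus $\{z'\in\Hy:|d(z,z')-T|\leq1\}$. This defines an operator on $L^2(X)$.

Take a separated family of geodesic segments $w$ of length $nT$. To each of them, associate the broken paths whose $j$-th vertex is within $1/2$ of $w(jT)$. These paths have probability at least $c_X(ce^{-T})^n$ for the Markov chain $\cA_0$, with $c_X>0$ independent of $n$. On each of them, the integral of $f$ is within $Cn$ of $\int_wf$. A broken path comes from $\cO(1)$ segments $w$. Comparing with $\langle\cA_\beta^n1,1\rangle$, we get
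\begin{equation}\label{e:press}
\cP(\beta f)\leq1+T^{-1}\log(C\|\cA_\beta\|).
\end{equation}

On functions of mean zero, the average over circles of radius $\rho$ has norm at most the value at $\rho$ of the spherical function of eigenvalue $1/5$. This value tends to $0$ as $\rho\to\infty$. Two consequences hold uniformly in $X$ and $f$ as $T\to\infty$. The norm $\vartheta_T$ of $\cA_0$ on functions of mean zero tends to $0$. By Chebyshev's inequality, so does the proportion $p_T$ of segments $[z,z']$ on which $\int f>\delta T$.

Let $\cA'$ be the part of $\cA_0$ coming from these segments. Take non-negative unit vectors $u,u'$, and split each at a height $\Lambda$. The part above $\Lambda$ has integral at most $1/\Lambda$, so
\[
\langle\cA'u,u'\rangle\leq\Lambda^2p_T+2(\Lambda^{-1}+\vartheta_T).
\]
Thus $\|\cA'\|\to0$ uniformly. For $\beta=1/(\delta T)$, the kernel of $\cA_\beta$ is at most that of $e\cA_0+e^{3/\delta}\cA'$. Hence $\|\cA_\beta\|\leq3$ when $T$ is large in terms of $\delta$ alone. By \eqref{e:var} and \eqref{e:press}, $\beta\nu(f)\leq1-\hKS(\nu)+C/T$, which gives the claim.
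\end{proof}

\end{document}
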